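# Edge-Connectivity Augmentation and Splitting-Off in Almost-Linear Time: Arbitrary Requirements and Directed Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cen, Li and Panigrahi solved edge-connectivity augmentation and splitting-off in near-linear time for undirected graphs with one uniform requirement. We give almost-linear-time algorithms for the general problems of Frank and Mader: undirected graphs with an arbitrary requirement for each pair of vertices, and directed graphs with a uniform requirement. We also solve minimum-cost rooted $k$-arc-connectivity in almost-linear time.

## 1. Results

An edge of weight $w$ stands for $w$ parallel edges. There are $n$ vertices, and $m\le\mathrm{poly}(n)$ is the total number of vertices, weighted edges and listed requirements. All input numbers are nonnegative integers bounded by $\mathrm{poly}(n)$. We write $\lambda(u,v)$ for the maximum number of edge-disjoint $u$–$v$ paths. "With high probability" (whp) means with probability $1-n^{-C}$ for any desired constant $C$.

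*Splitting off* the edges $us,sv$ replaces them by $uv$, discarding loops. A *complete splitting* at $s$ pairs up and splits off all edges at $s$.

**Theorem 1 (undirected graphs, arbitrary requirements).** The following problems have Las Vegas algorithms that whp use $O(\log n)$ Gomory–Hu tree computations on graphs of size $\tilde O(m)$, plus $\tilde O(m)$ time. Hence they take $m^{1+o(1)}$ time.

- (a) Given a graph on $V+s$ in which $s$ has even degree and no incident bridge, find a complete splitting at $s$ that preserves $\lambda(u,v)$ for **all** $u,v\in V$.
- (b) Given a graph and requirements $r(u,v)$, add edges of minimum total weight so that $\lambda(u,v)\ge r(u,v)$ for all pairs. Unlisted requirements are zero.

The optimum value in (b) is computed deterministically.

**Theorem 2 (directed graphs).** The following problems can be solved whp in $m^{1+o(1)}$ time.

- (a) Given a digraph on $V+s$ in which $s$ has equal in- and out-degree and $\lambda(u,v)\ge k$ for all $u,v\in V$, find a complete splitting at $s$ that leaves a $k$-arc-connected digraph.
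- (b) Add arcs of minimum total weight to make a given digraph $k$-arc-connected.

**Theorem 3 (rooted connectivity with costs).** Given a digraph with root $s$, capacities $w$ and costs $c$, one can whp find in $m^{1+o(1)}$ time a minimum-cost integer vector $0\le x\le w$ under which $\lambda(s,v)\ge k$ for all $v$, or report that none exists.

### Previous work

Mader [16, 17] proved that the splittings exist. Frank [11] gave polynomial algorithms for 1(b) and 2(b), and showed that arbitrary requirements in digraphs are NP-hard. The best previous bounds I know of are below, where $\Delta$ is the increase in connectivity.

| Problem | Previous bound |
|---|---|
| Undirected, uniform requirement | $\tilde O(m)$, Cen–Li–Panigrahi [6] |
| Undirected, uniform on a terminal set | $m^{1+o(1)}$, Cen–He–Li–Panigrahi [5] |
| Theorem 1 | $O(n)$ Gomory–Hu trees, hence $n\,m^{1+o(1)}$, Lau–Yung [15] and [5] |
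| Theorem 1(a), unweighted | $\tilde O(m+r_{\max}^3n)$ [15] |
| Theorem 2 | $O(n^2m\log(n^2/m))$, Gabow [13] |
| Theorem 2(b), unweighted | $O(k\Delta(m+\Delta n)\log n)$ [13]; $O(k\Delta m\log n)$ plus one complete splitting, Arkhipov–Kolmogorov [2] |
| Theorem 3 | Polynomial, by weighted matroid intersection |

Problem 1(b) with a single pair already computes the value of an undirected maximum flow. So removing our $m^{o(1)}$ factor would require a faster max-flow algorithm. We do not claim strongly polynomial bounds, and we do not optimize constants.

### Method

We follow Frank's scheme: attach a new vertex $s$ by a minimal set of edges, then split it off. Both steps are usually performed one vertex at a time.

- For undirected graphs, a centroid decomposition of one Gomory–Hu tree performs the first step in $O(\log n)$ batches (Section 3).
- For the second step, we split off a random batch of pairs and undo those inside a few families of minimum cuts. This restores every requirement, and a good fraction of the batch survives (Sections 4, 5 and 7).
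- For digraphs, both steps use Theorem 3. We prove it by combining the tree resampling of Fleischmann, Li, Saranurak and Wang [9] with LP duality (Section 6).

## 2. Preliminaries

Assume $|V|\ge2$. Let $d(X)$ be the weight of the cut $X$, and let $d^-(X),d^+(X)$ be the in- and out-degree in a digraph. All three are submodular. In undirected graphs,
$$d(X)+d(Y)=d(X\setminus Y)+d(Y\setminus X)+2\bar d(X,Y),\tag{1}$$
where $\bar d(X,Y)$ is the weight between $X\cap Y$ and the complement of $X\cup Y$. Among the minimum cuts that contain a given vertex and avoid a given set, one is contained in all the others. We call it the *smallest*.

A function $p$ on subsets of $V$ is *symmetric* if $p(X)=p(V\setminus X)$. It is *skew-supermodular* if every pair $X,Y$ satisfies at least one of
$$p(X)+p(Y)\le p(X\cap Y)+p(X\cup Y),\tag{$\alpha$}$$
$$p(X)+p(Y)\le p(X\setminus Y)+p(Y\setminus X).\tag{$\beta$}$$
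For symmetric requirements $r$, put $R(X)=\max\{r(u,v):u\in X,\ v\in V\setminus X\}$, with $R(\emptyset)=R(V)=0$. Then $R$ is symmetric and skew-supermodular [11]. Hence so is $R-d$, for any graph on $V$.

We use these known results.

- **Gomory–Hu trees.** Such a tree spans the vertex set. Deleting a tree edge $uv$ gives a minimum $u$–$v$ cut, and $\lambda$ of any pair is the minimum weight on its tree path. It can be computed deterministically in $m^{1+o(1)}$ time [1].
- **Flows.** Minimum-cost flow takes $m^{1+o(1)}$ time [4]. A fractional flow with integer demands can be rounded in near-linear time to a random integer flow with the same demands and the same expectation [14].
- **Mader's theorems.** The splittings in Theorems 1(a) and 2(a) exist [12, 16, 17]. We need this only when $s$ has small degree.
- **Arborescences.** If $k$ arcs enter every nonempty set avoiding the root, there are $k$ arc-disjoint spanning arborescences [8]. For $k=2$ they can be found in near-linear time [19].
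- **Total dual integrality.** Let $x^-(X)$ be the sum of $x$ over arcs entering $X$. The system $0\le x\le w$, $x^-(X)\ge k$ for all nonempty $X$ avoiding the root, is totally dual integral [10].

## 3. Reducing undirected augmentation to splitting-off

Let $p=R-d$. A *cover* is a vector $b\in\mathbb Z_{\ge0}^V$ with $b(X)\ge p(X)$ for all $X$. A set is *$b$-tight* if equality holds. The cover is *minimal* if every $v$ with $b(v)>0$ lies in a $b$-tight set.

**Lemma 4.** Let $T$ be a Gomory–Hu tree, $K\subseteq V$, and $C$ a component of $T-K$. If $X\cap K=\emptyset$, then $d(X\cap C)\le d(X)$.

*Proof.* Take a tree edge $yx$ with $y\in C$ and $x\in K$, and let $S$ be its side containing $x$. The set $S\setminus X$ also separates $x$ from $y$, so $d(S\setminus X)\ge d(S)$. By (1), $d(X\setminus S)\le d(X)$. These sides $S$ cover $V\setminus C$, so we can remove them from $X$ one after another. ∎

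**Lemma 5.** A minimal cover can be found deterministically with $O(\log n)$ Gomory–Hu computations on graphs of size $O(m)$, plus $\tilde O(m)$ time.

*Proof.* Take a centroid decomposition of a Gomory–Hu tree. Its top piece is $V$, and the children of a piece $C$ with centroid $x$ are the components of $C-x$ in the tree. There are $O(\log n)$ levels. Start from $b=0$ and process the levels bottom-up. For a piece $C$ with centroid $x$, set
$$b(x):=\max_{X\subseteq C}\,\bigl(p(X)-b(X)\bigr).\tag{2}$$

We show by induction that afterwards $b(X)\ge p(X)$ for all $X\subseteq C$. Let $X\subseteq C-x$ be nonempty, and let $u\in X$, $v\notin X$ attain $R(X)$. Let $C'$ be the child containing $u$. The set $X\cap C'$ still separates $u$ from $v$, so Lemma 4 and induction give
$$p(X)\le p(X\cap C')\le b(X\cap C')\le b(X).$$
Thus every set with a positive value in (2) contains $x$, and (2) covers all subsets of $C$. If $b(x)>0$, the maximizer becomes tight. It stays tight because later steps do not change $b$ on $C$. So the final $b$ is a minimal cover.

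To evaluate (2), merge $V\setminus C$ into a new vertex $s$ and add an edge $sv$ of weight $b(v)$ for each $v\in C$. Then (2) is the maximum of $0$ and the values $r(u,v)-\lambda(u,v)$ in this graph, over requirements with an end in $C$. The pieces of one level are disjoint, so their graphs have total size $O(m)$. Glue them at $s$, compute one Gomory–Hu tree, and use path-minimum queries. ∎

**Proof of Theorem 1(b) from 1(a).** The rest is Frank's argument [11].

*Removing marginal components.* Call a component $C$ *marginal* if $R(C)\le1$ and all requirements inside $C$ already hold. If $R(C)=0$, delete $C$. This keeps the optimum, since in any solution we may identify $C$ with an outside vertex.

If $R(C)=1$, let $w\notin C$ be joined to $C$ by a path of edges and positive requirements. Add an edge from $C$ to $w$ to the solution, and identify $C$ with $w$. Any solution of the new instance, together with this edge, solves the old one. Conversely, any old solution has an edge from $C$ to some $w'\notin C$. Identifying $C$ with $w'$ saves that edge, lowers no connectivity, and leaves $w$ connected to all requirement partners of $C$. So the optimum drops by exactly one.

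These steps can be done together. In each component of the graph formed by edges and positive requirements, use a single $w$, chosen in a non-marginal component if there is one. Then delete the marginal components with $R=0$. Only non-marginal components remain.

Every cover now has $b(C)\ge2$ for each component $C$. Indeed, either $p(C)\ge2$, or an unmet requirement splits $C$ into two sets with $p\ge1$.

*The lower bound.* Let $b$ be a minimal cover. Cover its support by $b$-tight sets of minimum total size. Suppose two of them, $X$ and $Y$, intersect. Under $(\alpha)$, $X\cup Y$ is tight. Under $(\beta)$, $b(X\cap Y)=0$ and both differences are tight. Either case contradicts the choice, so the sets are disjoint. Each new edge crosses at most two of them, so $b(V)\le2\,\mathrm{OPT}$.

*The solution.* Add a vertex $s$ with edges of weights $b(v)$, and one more edge if $b(V)$ is odd. All requirements now hold, and $s$ has no incident bridge. Theorem 1(a) gives a solution of weight at most $\lceil b(V)/2\rceil\le\mathrm{OPT}$. ∎

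## 4. Splitting off by random sampling

This section treats Theorems 1(a) and 2(a) together. Let $G$ be the current graph or digraph on $V+s$.

A *unit* is one of the parallel edges at $s$. It *lies in* $X\subseteq V$ if its other end does. Let $\mu(X)$ count the units in $X$, and put $M=\mu(V)$. A *pairing* $F$ is a set of disjoint pairs of units. In a digraph, each pair has one unit entering $s$ and one leaving $s$. Write $G^F$ for the result of splitting off $F$, and $i_F(X)$ for the number of pairs with both units in $X$. Call $F$ *admissible* if $G^F$ retains the required connectivities on $V$.

### 4.1 Slack

Define the *slack* $h(X)\ge0$ as follows.

- **Undirected:** $h=d-R$, where $R$ comes from $r=\lambda_G$.
- **Directed:** $h=\min(h^-,h^+)$ with $h^\pm=2(d^\pm-k)$, except that $h(\emptyset)=0$ and $h(V)=M$.

Splitting off $F$ lowers $d(X)$ by $2i_F(X)$, and $d^\pm(X)$ by $i_F(X)$. So $F$ is admissible if and only if $2i_F\le h$.

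In both cases, $p:=\mu-h$ is symmetric and skew-supermodular. In the undirected case, $p=R-d_{G-s}$.

In the directed case, put $p^\pm=\mu-h^\pm$. The identity $d^+(V\setminus X)=d^-(X)-\mu(X)+M/2$ gives $p^+(V\setminus X)=p^-(X)$, so $p$ is symmetric. If $X,Y$ are nested, disjoint, or have union $V$, then $(\alpha)$ or $(\beta)$ is an equality. Otherwise, if $p(X)$ and $p(Y)$ are attained with the same sign, submodularity gives $(\alpha)$. If the signs differ, the same argument for $X$ and $V\setminus Y$ gives $(\beta)$.

The next lemma says that sets of small slack are either all light, or cannot meet both of two fixed heavy sets substantially. It is a quantitative relative of Bernáth and Király's use of two minimal maximizers of $p$ [3].

**Lemma 6.** Let $0<\delta<1$. One of the following holds.

1. $\mu(X)\le h(X)+4\delta M$ for all $X$.
2. There are disjoint $A,B$ with $3\delta M\le\mu(A)\le M/2$ and $\mu(B)\ge2\delta M$ such that every $X$ satisfies
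$$h(X)\ge(1-\delta)\min\{\mu(X\cap A),\ \mu(X\setminus A)\},\tag{3}$$
$$h(X)\ge\min\{(1+\delta)\mu(X\cap A),\ (1+\delta)\mu(X\cap B),\ \delta M\}.\tag{4}$$

*Proof.* Let $P=\max p$. If $P\le4\delta M$, case 1 holds. Otherwise let $A$ maximize $p-\delta\mu$ over all sets, and let $B$ maximize it over subsets of $V\setminus A$. Then $p(A)\ge P-\delta M$. Symmetry gives $\mu(A)\le M/2$ and $p(B)\ge p(V\setminus A)-\delta M\ge P-2\delta M$. The size bounds follow from $\mu\ge p$.

If $(\beta)$ holds for $X,A$, then
$$p(X)\le p(X\setminus A)+p(A\setminus X)-p(A)\le\mu(X\setminus A)-\delta\mu(X\cap A).$$
So $h(X)\ge(1+\delta)\mu(X\cap A)$, which gives (3) and (4).

Otherwise $(\alpha)$ holds. With $Y=X\cup A$, it gives
$$h(X)\ge\mu(X\setminus A)+p(A)-p(Y).$$
Since $p(Y)\le p(A)+\delta\mu(X\setminus A)$, this proves (3). For (4), consider $Y,B$.

- Under $(\beta)$, the choice of $B$ and then of $A$ gives $p(Y)\le p(Y\setminus B)-\delta\mu(X\cap B)\le p(A)+\delta\mu(X\setminus(A\cup B))-\delta\mu(X\cap B)$. Hence $h(X)\ge(1+\delta)\mu(X\cap B)$.
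- Under $(\alpha)$, $p(Y)\le\mu(X\cap B)+P-p(B)$. Hence $h(X)\ge p(A)+p(B)-P\ge\delta M$. ∎

### 4.2 One round

We use $\ell=2$ for graphs and $\ell=\Theta(\log n)$ for digraphs. Set
$$\delta=\frac1{100\ell},\quad \varepsilon=\delta^6,\quad \Lambda=\lceil\varepsilon^{-3}n\ln(n+1)\rceil,\quad q=\max\{1,\lfloor M/\Lambda\rfloor\},\quad N=\lfloor\varepsilon M/q\rfloor.$$
Call $X$ *near-tight* if $h(X)\le3\varepsilon M$. A *near-tight subpartition* is a family of disjoint near-tight sets.

While $M\ge1/\varepsilon$, perform the following round.

1. Group the units at each vertex into *bundles* of $q$, separately for each direction, leaving fewer than $q$ over.
2. Draw $N$ independent *samples*. A sample consists of two independent uniform units. In a digraph, the first is uniform among units entering $s$, and the second among units leaving $s$.
3. Call a sample *clean* if its units lie in two different bundles that contain no unit of another sample. For each clean sample, match its two bundles into $q$ pairs. This gives a pairing $F$ with $|F|\le\varepsilon M$.
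4. Run a *filter* that selects a subset of $F$, and split off that subset.

Steps 1–3 take $\tilde O(n)$ time, with bundles represented as intervals, and add $\tilde O(n)$ weighted edges. A sampled unit is left over with probability at most $2n(q-1)/M\le2\varepsilon$. It shares a bundle with another sampled unit with probability at most $2N\cdot2q/M\le4\varepsilon$. So a sample is clean with probability at least $1-12\varepsilon$.

A sample *survives* if it is clean and the filter keeps all its $q$ pairs. We will construct filters with three properties.

- **(F1)** The output is admissible.
- **(F2)** There are $\ell$ near-tight subpartitions, which may depend on $F$, such that each clean sample that does not survive lies inside one of their sets.
- **(F3)** If $q=1$, each sample survives with probability at least $\delta^2$.

**Lemma 7.** Fix $\ell$ near-tight subpartitions. With probability at least $2\delta$, a sample lies inside none of their sets.

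*Proof.* Each unit of the sample lands in a given set $S$ with probability at most $2\mu(S)/M$. In case 1 of Lemma 6, near-tight sets have $\mu\le5\delta M$. The sample then lies inside one of the sets with probability at most $10\delta\ell=1/10$.

In case 2, let $a_1,a_2$ be the probabilities that the two units lie in $A$. Then $a_1+a_2=2\mu(A)/M\in[6\delta,1]$. So exactly one unit lies in $A$ with probability
$$a_1+a_2-2a_1a_2\ge(a_1+a_2)/2\ge3\delta.$$
For near-tight $X$, (3) shows that $X\cap A$ or $X\setminus A$ has at most $4\varepsilon M$ units. Thus the sample lies inside $X$ with exactly one unit in $A$ with probability at most $2(2/M)^2\cdot4\varepsilon M\cdot\mu(X)$. Summing over all the sets gives at most $32\varepsilon\ell\le\delta$. ∎

**Lemma 8.** Under (F1)–(F3), whp $M<1/\varepsilon$ after $O(\delta^{-8}\log n)$ rounds.

*Proof.* We claim that at least $\delta^2N$ samples survive in expectation. For $q=1$ this is (F3).

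If $q>1$, then $N\ge\varepsilon\Lambda/2$. Fix $\ell$ near-tight subpartitions. By Lemma 7 and Hoeffding's inequality, at least $1.5\delta N$ samples lie inside none of their sets, except with probability $e^{-N\delta^2/2}$. There are at most $(n+1)^{n\ell}$ choices of subpartitions. By the choice of $\Lambda$, the bound holds for all of them simultaneously with probability at least $2/3$. By (F2), at least $\delta N-12\varepsilon N\ge\delta^2N$ samples survive in expectation.

Each survivor lowers $M$ by $2q$, and $N\ge\varepsilon M/(2q)$. So the expected decrease is at least $\delta^2\varepsilon M=\delta^8M$. Initially $M\le\mathrm{poly}(n)$, and Markov's inequality finishes the proof. ∎

To prove (F3), we fix one sample $e$ and condition on the others. Let $F^-$ be the pairing that step 3 forms from the other samples alone. If $e$ is clean, then $F=F^-+e$.

## 5. The undirected filter

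### 5.1 Construction

Compute a Gomory–Hu tree $T$ of $G$, and let $sz$ be a heaviest tree edge at $s$. If a tree path between vertices of $V$ uses $sz$, it also uses another edge at $s$, which is no heavier. This has two consequences.

- **(Z1)** Any two vertices of $V$ have a minimum cut with $s$ and $z$ on the same side.
- **(Z2)** $R(X)$ is attained by an edge of the tree on $V$ obtained from $T$ by contracting $sz$.

The filter has two steps.

**Step 1.** For $u\in V-z$, let $X_u$ be the smallest minimum cut in $G^F$ that contains $u$ and avoids $\{s,z\}$. Discard all pairs inside some $X_u$. Let $F_1$ be the rest.

**Step 2.** If $F_1$ is admissible, output it. Otherwise choose $u,v\in V$ maximizing $\lambda_G(u,v)-\lambda_{G^{F_1}}(u,v)$. Name them so that some minimum $u$–$v$ cut of $G^{F_1}$ has $s$ on the side of $v$. Let $Z$ be the smallest minimum cut in $G^{F_1}$ that contains $u$ and avoids $\{v,s\}$. Discard all pairs inside $Z$, and output the rest, $F_2$.

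The filter takes $O(1)$ Gomory–Hu computations. For Step 1, merge $s$ and $z$ into a root, multiply all weights by $n$, and join each vertex to the root by an extra edge of weight one. Then $X_u$ is the unique minimum cut between $u$ and the root. So the maximal sets $X_u$ are the subtrees of the root's children in a Gomory–Hu tree, and in particular they are disjoint. For Step 2, by (Z2) only $|V|-1$ pairs need checking, and $Z$ is found as in Step 1.

**Lemma 9.** The filter satisfies (F1) and (F2).

*Proof.* Let $d_0,d_1,d_2$ be the cut functions of $G^F,G^{F_1},G^{F_2}$, and put $h_j=d_j-R$. Discarding pairs raises the cut value of a set $X\subseteq V$ at least as much as that of any subset of $X$.

Let $\emptyset\ne Y\subseteq V-z$, and let $u\in Y$, $v\notin Y$ attain $R(Y)$. No pair of $F_1$ lies inside $X_u$, so
$$\begin{aligned}d_1(Y)&\ge d_1(Y\cap X_u)+d_1(Y\cup X_u)-d_1(X_u)\\&\ge d(Y\cap X_u)+d_0(Y\cup X_u)-d_0(X_u)\ \ge\ \lambda_G(u,v).\end{aligned}$$
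Hence **every set with $h_1<0$ contains $z$.**

Suppose such a set $Y$ exists. Then $Z$ minimizes $h_1$, and $z\in Y\cap Z$. If $R$ satisfied $(\beta)$ on $Y,Z$, we would get $0>h_1(Y)+h_1(Z)\ge h_1(Y\setminus Z)+h_1(Z\setminus Y)\ge0$. So $(\alpha)$ holds, and
$$h_2(Y)\ge h_2(Y\cap Z)+h_2(Y\cup Z)-h_2(Z)\ge h(Y\cap Z)+h_1(Y\cup Z)-h_1(Z)\ge0.$$
This proves (F1).

By (Z1), $d_0(X_u)\le\lambda_G(u,z)\le R(X_u)$, so $h(X_u)\le2|F|$. Also $h(Z)\le2|F|$. The maximal sets $X_u$ and the family $\{Z\}$ therefore give (F2). ∎

### 5.2 Dangerous sets

For any graph $H$ on $V+s$, let $R_H$ and $h_H=d_H-R_H$ be defined from its own connectivities. Call $X\subseteq V$ *tight* if $h_H(X)=0$, and *dangerous* if $h_H(X)\le1$. Part (i) below adapts Frank's proof of Mader's theorem [12].

**Lemma 10.** Let $W$ be a set of units of $H$ that are not bridges. Each $a\in W$ can be assigned at most two dangerous sets containing it, and the assigned sets can be divided into two classes, so that:

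- (i) If two distinct units of $W$ lie in a common dangerous set, then one lies in a set assigned to the other.
- (ii) If $t$ assigned sets of one class all contain the same two units of $W$, then their union $X$ has $h_H(X)\le t$.

*Proof.* Assume $W\ne\emptyset$ and drop the subscript $H$. According to whether $R$ satisfies $(\alpha)$ or $(\beta)$ on $X,Y$, we have
$$h(X)+h(Y)\ge h(X\cap Y)+h(X\cup Y)\tag{5}$$
or
$$h(X)+h(Y)\ge h(X\setminus Y)+h(Y\setminus X)+2\bar d(X,Y).\tag{6}$$

*Contracting tight sets.* Let $S\ne\emptyset$ be tight. It is a minimum cut between some $u_0\in S$ and $v_0\in V\setminus S$. By the Gomory–Hu uncrossing lemma, any two vertices of $(V\setminus S)+u_0$ have a minimum cut that does not split $S$. So contracting $S$ preserves the slack of every set that does not split $S$.

If $X$ is dangerous, apply (5) or (6) to $X,S$. Either $X\cup S$ is dangerous, or $X\setminus S$ is dangerous and contains all units of $X$. So units in a common dangerous set remain in one after the contraction. Contraction creates no bridges.

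We may therefore assume that all nonempty tight sets are singletons. The side of a minimum $u$–$v$ cut that avoids $s$ is tight, so now $\lambda(u,v)=\min\{d(u),d(v)\}$. Order $V$ by nondecreasing degree, and order $W$ consistently with its ends.

*(i)* Let $a\in W$ have end $v$. Assign to $a$ a smallest family of dangerous sets containing $v$ that covers all later units sharing a dangerous set with $a$. Suppose it has at least three members $X_1,X_2,X_3$. Each $X_i$ contains a vertex $x_i$ that lies in no other member and has $d(x_i)\ge d(v)$.

We claim that (6) holds for each pair $X_i,X_j$. If not, (5) holds. The union is not dangerous, by minimality of the family, so $X_i\cap X_j$ is tight and equals $\{v\}$. Since $x_i$ can replace $v$, we have $R(X_i-v)\ge R(X_i)$, and likewise for $j$. So $(\beta)$, and hence (6), holds after all.

The unit $a$ is counted in $\bar d(X_i,X_j)$. Thus (6) forces $\bar d(X_i,X_j)=1$ and $X_i\setminus X_j=\{x_i\}$. Hence $X_i=I+x_i$, where $I=X_1\cap X_2\cap X_3$. Every edge leaving $I$ is counted in some $\bar d(X_i,X_j)$, so $a$ is the only such edge. Then $a$ is a bridge, a contradiction.

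*(ii)* Let $y$ be the last vertex, and classify sets by whether they contain $y$. Let $X_1,\dots,X_t$ be as in (ii). No two of them satisfy $(\beta)$, since (6) would give $2\ge4$.

- If they avoid $y$, let $u_i$ be the last vertex in $X_i$, and index so that $u_1$ is the latest of these. Then $u_i\in X_1$ for all $i$.
- If they contain $y$, let $u_i$ be the last vertex outside $X_i$. It exists because $h(V)\ge2$. Index so that $u_1$ is the earliest of these. Then $u_1\notin X_i$ for all $i$.

To justify both conclusions, note that $R(X_i)=d(u_i)$. If a conclusion failed, one of $X_1\setminus X_i$ and $X_i\setminus X_1$ would contain $u_1$ and the other $u_i$. Neither contains $y$, so $(\beta)$ would hold.

Put $U_i=X_1\cup\dots\cup X_i$. In both cases $U_{i-1}\cap X_i$ separates $u_i$ from $y$, so
$$d(U_i)\le d(U_{i-1})+d(X_i)-d(u_i)\le d(U_{i-1})+1.$$
Also $U_t$ separates $u_1$ from $y$, so $R(U_t)\ge R(X_1)$. Hence $h(U_t)\le t$. ∎

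### 5.3 A sample survives

**Lemma 11.** The filter satisfies (F3).

*Proof.* Let $F_1^-$ be the result of Step 1 on $F^-$. Define two graphs that do not depend on $e$:

- $H_1$ is $G^{F^-}$ plus an edge $sz$ heavier than all other edges together.
- $H_2$ is $G^{F_1^-}$.

By (Z1), their connectivities on $V$ are at most those of $G$. Therefore
$$h\le h_{H_j}+2\varepsilon M\qquad(j=1,2).\tag{7}$$

*Claim: if $e$ is clean and lies inside no dangerous set of $H_1$ or $H_2$, then it survives.*

In $H_1$, splitting off $e$ preserves every $\lambda(u,z)$. The smallest minimum $u$–$z$ cut is tight, so $e$ is not inside it. That cut and all its subsets keep their values. Thus Step 1 finds the same sets $X_u$ for $F$ as for $F^-$, and $F_1=F_1^-+e$.

Now let $u,v,Z$ be chosen in Step 2, and let $Y\subseteq V$ be a minimum $u$–$v$ cut of $H_2$. Then $e$ is not inside $Y$, and $Y$ is also a minimum $u$–$v$ cut of $G^{F_1}$. In particular $h_1(Y)<0$, so $z\in Y$. If $u\notin Y$, then (1) shows that $Z\setminus Y$ is another minimum $u$–$v$ cut. It would have $h_1<0$ and avoid $z$, which is impossible. So $u\in Y$, hence $Z\subseteq Y$, and $e$ is not inside $Z$. This proves the claim.

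Apply Lemma 10 to $H_j$, with $W_j$ the units of $G$ that remain in $H_j$ and are not bridges there. A bridge at $s$ is the only unit in its component of $H_j-s$. Since $G$ has no bridge at $s$, that component also contains a unit that was split off. So $H_j$ has at most $2\varepsilon M$ bridges at $s$. Except with probability $12\varepsilon+8\varepsilon$, the sample $e$ is therefore clean with both units in $W_1\cap W_2$.

Say that $e$ has a *conflict* if, for some $j$, both its units are in $W_j$ and one lies in a set assigned to the other. By the claim and Lemma 10(i), it suffices to show that there is no conflict with probability at least $1.6\delta^2$.

In case 1 of Lemma 6, assigned sets are near-tight by (7), so each has at most $5\delta M$ units. There are two graphs, two units, and two sets per unit. A conflict thus has probability at most $40\delta=1/5$.

In case 2, fix $j$. Call a unit in $A$ *rich* if one of its assigned sets contains at least $\mu(B)/20$ units of $W_j$ that lie in $B$. We show that at most $\mu(A)/20$ units in $A$ are rich.

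Otherwise there are at least $\delta M/10$ rich units, each with a set containing at least $\delta M/10$ units of $W_j$. A random pair of distinct units of $W_j$ lies in such a set with probability at least $(\delta/10)^2/2$. By averaging over pairs and the two classes, there are $t=\lfloor\delta^3M/4000\rfloor$ rich units whose sets are in one class and share two units of $W_j$.

Let $X$ be the union of these sets. It has at least $t$ units in each of $A$ and $B$. By (4), (7) and Lemma 10(ii),
$$(1+\delta)t\le h(X)\le t+2\varepsilon M.$$
But $\delta=1/200$ and $M\ge\delta^{-6}$, so $\delta t\ge\delta^4M/8000>2\varepsilon M$. This is a contradiction.

The same bound holds with $A$ and $B$ exchanged. With probability at least $4\delta^2$, the first unit of $e$ is in $A$ and the second is in $B$. Given this, for each graph and each unit, the unit is rich with probability at most $1/20$. If it is not rich, its two sets cause a conflict with probability at most $2/20$. The conditional probability of a conflict is thus at most $4\cdot3/20=0.6$, as required. ∎

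**Proof of Theorem 1(a).** Admissible splitting creates no bridge at $s$. Indeed, distinct neighbours of $s$ have $\lambda\ge2$, and a bridge at $s$ would separate two of them because the degree stays even.

By Lemmas 8, 9 and 11, whp $O(\log n)$ rounds reduce $M$ to a constant. Then repeatedly test all pairs of units and split off an admissible one, which exists by Mader's theorem. Every splitting performed is admissible, so the output is always correct. ∎

## 6. Minimum-cost rooted connectivity

We now prove Theorem 3. The flow network and the resampling step are from [9], where they find one minimum cut. Chandrasekaran and Sagar [7] adapted them to optimal partitions of undirected graphs. We add costs and use dual solutions as a potential, which recovers an exact optimal subgraph.

**Making the optimum unique.** Delete loops and arcs entering $s$. For each $v$, add an auxiliary arc $sv$ of capacity $k+1$ and cost greater than $c\cdot w$. An optimum uses these arcs exactly when the original instance is infeasible.

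As in the isolation lemma [18], replace $c_e$ by $Kc_e+\pi_e$. Here the $\pi_e$ are independent and uniform in $\{1,\dots,\Pi\}$, and $K>\Pi\sum_ew_e$. New integer optima are old optima. As a function of one $\pi_e$, the optimum is concave with integer slopes in $[0,w_e]$. Two optima can differ on $e$ only at one of its at most $w_e$ breakpoints. So for a large polynomial $\Pi$, whp the integer optimum $x^*$ is unique.

Multiply all costs by $1+\max_ew_e$, and call the result $c$. Then $x^*$ is also optimal for every cost vector $c\pm\mathbf 1_e$. List these vectors as $c^1,\dots,c^J$. Their average is $c$. Since costs are positive, $x^*$ is a sum of $k$ spanning arborescences.

**Dual solutions.** These are used only in the analysis. For each $j$, total dual integrality gives nonnegative integers $y^j_X,\eta^j_e$ with
$$\sum_{X:\ e\text{ enters }X}y^j_X\le c^j_e+\eta^j_e,\qquad k\sum_Xy^j_X-w\cdot\eta^j=c^j\cdot x^*.$$
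The auxiliary arcs are not saturated by $x^*$, so $\eta^j$ vanishes on them. This gives $\sum_Xy^j_X\le\mathrm{poly}(n)$. For any real vector $0\le x\le w$, multiplying the constraints by $x_e$ and summing gives
$$\sum_Xy^j_X\bigl(x^-(X)-k\bigr)\le c^j\cdot(x-x^*).\tag{8}$$

**A flow relaxation.** For a spanning arborescence $T$, consider the following flow problem.

- Each vertex $v\ne s$ supplies $k$.
- It sends an amount $x_e\le w_e$, at cost $c_e$ per unit, to each arc $e$ entering $v$.
- The arc $e$ forwards this to arcs of $T$ on the undirected tree path between its ends.
- Each arc of $T$ absorbs $k$.

Heavy-light decomposition and segment trees represent this network with $O(m\log^2n)$ arcs [9]. It has three properties.

(a) *The vector $x^*$ is feasible.* Deleting $i$ arcs from $T$ leaves $i+1$ components. Any spanning arborescence has at least $i$ arcs between different components. By Hall's theorem, its arcs can be matched to tree arcs on their paths. Sum these matchings over the $k$ arborescences of $x^*$.

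(b) *If $T$ enters $X$ exactly once, then every feasible $x$ has $x^-(X)\ge k$.* Here $T[X]$ is connected. So arcs inside $X$ carry at most $k(|X|-1)$ of the $k|X|$ supplied by $X$. This does not use the capacities.

(c) *From a feasible flow one can sample, in $\tilde O(m)$ time, an arborescence $T'$ with $\mathbb E[\mathbf 1_{T'}]=(\mathbf 1_T+x/k)/2$.* Divide the flow by $k$ and round it. This selects one arc into each nonroot vertex, with expectation $x/k$. By (b) with $k=1$, these arcs and $T$ together enter every nonempty set avoiding $s$ at least twice. Split them into two arborescences and choose one uniformly.

**The algorithm.** Start with any $T$. Repeat $O(\log n)$ times: compute a minimum-cost flow $x$, and replace $T$ by $T'$. Output the last $x$.

To analyze it, define the nonnegative integer
$$\Phi(T)=\sum_j\sum_Xy^j_X\bigl(\mathbf 1_T^-(X)-1\bigr)\le\mathrm{poly}(n).$$
By (a), $c\cdot(x-x^*)\le0$. So the sum of the left sides of (8) over all $j$ is at most zero. By (c), $\mathbb E[\Phi(T')\mid T]\le\Phi(T)/2$. Hence whp $\Phi(T)=0$ in the last iteration.

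In that event, $T$ enters every set with some $y^j_X>0$ exactly once. By (b) and (8), $(c\pm\mathbf 1_e)\cdot(x-x^*)\ge0$ for every arc $e$ and both signs. Since $c\cdot(x-x^*)\le0$, this forces $x=x^*$. ∎

## 7. Directed splitting-off and augmentation

### 7.1 One pass

Let sample $i$ consist of units $u_is$ and $sv_i$, and suppose that $x_i$ of its pairs are currently kept. An *in-pass with root $a\in V$* starts from $G$ and goes through the samples in order. For each $i$, it splits off the largest amount $x_i'\le x_i$ that keeps $d^-(X)\ge k$ for all nonempty $X\subseteq V-a$. An *out-pass* does the same for $d^+$.

During a pass, call such a set *tight* if its current degree is $k$. By submodularity, intersecting tight sets have a tight union. So at any time the maximal tight sets are disjoint. They have $h\le2|F|$, and thus form a near-tight subpartition. Every processed sample with $x_i'<x_i$ lies inside one of them.

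**Lemma 12.** A pass can be computed with one call to Theorem 3.

*Proof.* Consider an in-pass after $j$ samples. The total amount split off is the sum of $d^-_G(X)-k$ over the maximal tight sets, plus the full amounts of those processed samples that lie inside none of them. No feasible choice for these $j$ samples has a larger total. So $x'$ maximizes every prefix sum, and is the unique maximizer of $\sum_i(N+1-i)x_i'$.

Split off all the amounts $x_i$ in $G$, and merge $a$ and $s$ into the root. Replace the new arc $u_iv_i$, even if it is a loop, by a vertex $t_i$ and three arcs:

- $u_it_i$, with capacity $k$ and cost $0$;
- $t_iv_i$, with capacity $x_i$ and cost $0$;
- $st_i$, with capacity $x_i$ and cost $N+1-i$.

All other arcs cost $0$. Suppose we buy $y_i$ of the arc $st_i$ and all of the free arcs. Fix a nonempty $X\subseteq V-a$ and put each $t_i$ on its cheaper side. Gadget $i$ contributes $y_i$ to the in-degree if $u_i,v_i\in X$. It contributes $\min\{x_i,k+y_i\}$ if only $v_i\in X$, and $0$ if $v_i\notin X$.

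After truncation at $k$, these are exactly the contributions when $x_i-y_i$ pairs are split off. Sets consisting only of vertices $t_i$ have in-degree at least $k$. So a minimum-cost solution gives $x'=x-y$. ∎

### 7.2 The directed filter

Run $\ell/2$ in-passes and then $\ell/2$ out-passes, each on the output of the previous one. Each root is the end of an independent uniformly random unit of $G$.

**Lemma 13.** This filter satisfies (F2) and (F3), and satisfies (F1) whp. The last statement also holds, for any $M$, when $F$ is a single pair.

*Proof.* The maximal tight sets at the end of each pass give (F2).

For (F3), condition on the roots and on all samples except $e$. The decisions on a sample do not depend on the pairs of later samples. When $q=1$, a pass drops a clean $e$ only if it lies inside a set that is tight just before its turn. These $\ell$ subpartitions are determined by $F^-$ and the roots. By Lemma 7, $e$ survives with probability at least $2\delta-12\varepsilon\ge\delta^2$.

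For (F1), it suffices to treat in-degrees, because out-degrees are symmetric and passes never lower a degree. Let $g=d^--k$ after splitting off the currently kept pairs. Call $\emptyset\ne X\subsetneq V$ *violated* if $g(X)<0$. Such a set has $h(X)\le2|F|-2$. Also $p(X)=p(V\setminus X)\le M-\mu(X)$, so $h(X)\ge2\mu(X)-M$. Hence
$$\mu(V\setminus X)\ge M/2-|F|+1>M/3.\tag{9}$$

After the first pass, every violated set contains the first root. Before each later pass, fix a violated set $Z$ of minimum $g$, if one exists. Call the pass *successful* if its root lies outside $Z$. By (9), this has conditional probability at least $1/3$.

Let $g'$ be the function after a successful pass, and let $Y$ still be violated. We claim that $Y\cup Z=V$. Otherwise
$$g'(Y)\ge g'(Y\cap Z)+g'(Y\cup Z)-g'(Z)\ge0+g(Y\cup Z)-g(Z)\ge0.$$
Here we used that $Y\cap Z$ is nonempty and avoids the root, and that dropping pairs raises $g(Y\cup Z)$ at least as much as $g(Z)$.

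So a violated set that remains after two successful passes would give three sets with pairwise disjoint complements, contradicting (9). With $\ell=\Theta(\log n)$, whp no violated set remains. ∎

**Proof of Theorem 2(a).** By Lemmas 8, 12 and 13, polylogarithmically many calls to Theorem 3, each of size $\tilde O(m)$, reduce $M$ below $1/\varepsilon=\mathrm{polylog}(n)$. On a single pair, the filter is whp an exact test of admissibility. Finish by repeatedly testing all pairs and splitting off an admissible one, which exists by Mader's theorem. ∎

**Proof of Theorem 2(b).** Fix $a\in V$. By Theorem 3, find $b\in\mathbb Z_{\ge0}^{V-a}$ of minimum total with $d^-(X)+b(X)\ge k$ for all nonempty $X\subseteq V-a$. For this call, the root is $a$, existing arcs are free, and new arcs from $a$ have cost one and capacity $k$.

For the analysis, give $b(a)$ the least nonnegative value that extends the inequality to all $\emptyset\ne X\subsetneq V$. Every vertex in the support of $b$ then lies in a set where equality holds. Following Frank [11], consider the maximal such sets. By submodularity, there are two cases.

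- They are pairwise disjoint. No arc enters two of them, so $b(V)\le\mathrm{OPT}$.
- Two of them, $X$ and $Y$, have union $V$. No arc enters both, so $b(V)\le b(X)+b(Y)\le\mathrm{OPT}$.

So for every $\gamma\ge\mathrm{OPT}$, setting $b(a)=\gamma-b(V-a)$ satisfies all the inequalities with total $\gamma$. Obtain a vector $b'$ for out-degrees in the same way. Add a vertex $s$ with arcs $sv$ of weight $b(v)$ and $vs$ of weight $b'(v)$. Theorem 2(a) applies and gives an augmentation of weight at most $\gamma$.

Finally, binary search over $\gamma\in[0,nk]$. For each guess, run this procedure, rejecting if a weight is negative or the time bound is exceeded. Check the output by applying Theorem 3 to it and to its reverse. Whp a guess is accepted exactly when $\gamma\ge\mathrm{OPT}$. ∎
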